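\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\tw}{\tilde{\omega}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dv}{\mathrm{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Integral estimates for symplectic Calabi-Yau]{Integral estimates for the symplectic Calabi-Yau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an unconditional $L^{1+\ve}$ estimate for solutions of the Calabi-Yau equation on symplectic $4$-manifolds, and show that it is optimal if the volume form may degenerate. We also replace the sup norm in Tosatti's Cheng-Yau type estimate by an $L^p$ norm with $p>4$. We then prove Donaldson's conjecture for all volume forms near any K\"ahler structure, and in the presence of any circle symmetry.
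\end{abstract}

\maketitle

\section{Introduction}
By Yau's theorem \cite{Ya}, a K\"ahler metric on a compact complex manifold is controlled in $C^\infty$ by its cohomology class and its volume form. Donaldson \cite{Do} conjectured that in real dimension $4$ this does not require the complex structure to be integrable.

Let $(M^4,J)$ be a closed connected almost-complex manifold. A symplectic form $\omega$ tames $J$ if $\omega(X,JX)>0$ for $X\neq 0$, and is compatible with $J$ if it is moreover of type $(1,1)$. We fix a taming form $\omega$, and write $g$ for the Hermitian metric with fundamental form $\omega^{(1,1)}$ and $dV$ for its Riemannian volume form. Let $\tw$ be a compatible symplectic form, with metric $\ti{g}$, which solves
\begin{equation}\label{scy}
\tw^2=\sigma=\varrho\, dV,\qquad [\tw]=[\omega],
\end{equation}
where $\varrho>0$ is smooth. A \emph{background} constant is one that depends only on bounds on $(M,J)$ and $\omega$. A \emph{uniform} constant may also depend on bounds on $\log\varrho$ and its derivatives.

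\begin{conjecture}[Donaldson]\label{con}
For each $k\geq 0$, the norm $\|\tw\|_{C^k(M,g)}$ is bounded by a uniform constant.
\end{conjecture}

Tosatti-Weinkove-Yau \cite{TWY} proved that all these bounds follow from a uniform bound for $\tr{g}{\ti{g}}$, which they obtained under a curvature condition on $g$. Earlier, Weinkove \cite{We} had treated compatible $\omega$ when the Nijenhuis tensor $N_J$ is small in $L^1$, with a threshold that depends on $\sigma$. The conjecture is also known for certain symmetric data on torus bundles \cite{TW1,FLSV,BFV,TW2,Ve}, and in general it has been reduced to integral bounds for an almost-K\"ahler potential \cite{TWY,TW2,GP}. Donaldson's related question, whether a tamed $J$ admits a compatible form, was recently answered in \cite{OA} by a method that does not involve \eqref{scy}.

The closest result to ours is due to Tosatti \cite{To}. Write
\begin{equation}\label{prim}
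\tw=\omega+da,
\end{equation}
and let $a_0$ be the choice of $a$ with the least $L^2(\ti{g})$ norm, i.e. the one which is $\ti{g}$-coclosed and orthogonal to the $\ti{g}$-harmonic forms. He proved the Cheng-Yau type estimate
\begin{equation}\label{tos}
\tr{g}{\ti{g}}\leq C\big(1+\sup_M|a_0|^2_{\ti{g}}\big).
\end{equation}
Our main result has two parts: an estimate with no unknown quantity on the right, and an integral version of \eqref{tos}.

\begin{theorem}\label{main}
Let $\tw$ solve \eqref{scy}.

\noindent{\rm (a)} There are a background constant $\ve>0$, and a constant $C$ depending only on the background and on $\|\varrho\|_{C^2}$, such that
\begin{equation}\label{uncond}
\int_M(\tr{g}{\ti{g}})^{1+\ve}\,dV+\int_M|a_0|^2_{\ti{g}}\,\sigma\leq C.
\end{equation}
{\rm (b)} Given $p>4$ and $\gamma>\frac{2p}{p-4}$, there is a uniform $C$ such that every $a$ as in \eqref{prim} satisfies
\begin{equation}\label{cond}
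\tr{g}{\ti{g}}\leq C\Big(1+\big\||a|_{\ti{g}}\big\|_{L^p}\Big)^{\gamma}.
\end{equation}
\end{theorem}

The method gives the whole conjecture in two general situations.

\begin{theorem}\label{cases}
Conjecture \ref{con} holds in each of the following cases.

\noindent{\rm (a)} $\|N_J\|_{L^1}+\|\omega-\omega^{(1,1)}\|_{L^1}\leq\delta_0$, where $\delta_0>0$ is a background constant, in particular independent of $\sigma$.

\noindent{\rm (b)} $J$ and $\sigma$ are invariant under a nontrivial circle action. Here the constants also depend on the action.
\end{theorem}

On a K\"ahler surface, $\sup_M\tr{g}{\ti{g}}$ is bounded in terms of $\|\varrho\|_{C^2}$, with no lower bound on $\varrho$ \cite{Ya,Bl}. This form of Yau's estimate fails in the symplectic setting, and the exponent in \eqref{uncond} cannot be replaced by any fixed number larger than $1$.

\begin{theorem}\label{sharp}
For every $p>1$ there are a closed almost-K\"ahler $4$-manifold $(M,J,\omega)$ and compatible symplectic forms $\tw_s\in[\omega]$, $0<s\leq s_0$, such that as $s\to0$ the forms $\tw_s^2=\varrho_s\,dV$ converge in $C^\infty$, while
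$$\|\tr{g}{\ti{g}_s}\|_{L^p}\to\infty,\qquad \sup_M\tr{g}{\ti{g}_s}\geq C^{-1}\big(\inf_M\varrho_s\big)^{-\frac{1}{2(p-1)}}.$$
\end{theorem}

Some comments are in order.\\

\noindent 1. We neither prove nor disprove Conjecture \ref{con} in general. Theorem \ref{main} bounds $|a_0|_{\ti{g}}$ in $L^2$, and shows that a bound in $L^{p}$ with $p>4$ would suffice. In Theorem \ref{sharp} we have $\inf\varrho_s\to0$, so it shows that a proof of the conjecture must use the lower bound on $\sigma$ already in the bound for $\tr{g}{\ti{g}}$.\\

\noindent 2. Estimate \eqref{cond} needs no gauge condition. Its exponent approaches the exponent $2$ of \eqref{tos} as $p\to\infty$, but does not reach it. Along the way we show that an $L^r$ bound for $\tr{g}{\ti{g}}$ with $r>2$ implies a sup bound. This is the threshold found by B\l ocki-Dinew \cite{BD} for the Monge-Amp\`ere equation in $\mathbb{C}^2$.\\

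\noindent 3. By \eqref{uncond}, solutions cannot concentrate mass along $J$-holomorphic curves, or along any null set. In fact, if $\tw_j^2=\sigma_j\to\sigma>0$ in $C^2$, then $\tw_j$ converges in $L^{1+\ve/2}$ to a closed positive $(1,1)$-form which solves \eqref{scy} almost everywhere. To see this, let $\lambda_1,\lambda_2$ be the eigenvalues of $\tw_k$ with respect to $\tw_j$. Then $\lambda_1\lambda_2\to1$ as $j,k\to\infty$, and
$$\frac12\int_M(\sqrt{\lambda_1}-\sqrt{\lambda_2})^2\sigma_j=\int_M\tw_j\wedge\tw_k-\int_M\sqrt{\sigma_j\sigma_k}\to0.$$
So the sequence is Cauchy in measure, and \eqref{uncond} gives the convergence.\\

\noindent 4. If $b^+(M)=1$ and $\omega$ is compatible, then solvability of \eqref{scy} is an open condition \cite{Do,We}. The continuity method therefore solves \eqref{scy} for every $\sigma$ with $\int_M\sigma=\int_M\omega^2$ in case (a) of Theorem \ref{cases}, and for every such invariant $\sigma$ in case (b).\\

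The proofs rest on a substitute for the $\partial\overline{\partial}$-Lemma. As in \cite{We}, we write $\tw=\omega+dd^c\vp+db$. Elliptic theory suggests that $b$ is as singular as $\vp$, which for a general positive current has logarithmic poles. We show that, because of a cancellation, $b$ is always bounded.

\section{Proof of Theorem \ref{main}}
For a $1$-form $\beta$ put $J\beta=-\beta\circ J$, and let $d^cf=Jdf$. Unlabeled norms refer to $g$, and functions are integrated against $dV$. We write
$$u=\tr{g}{\ti{g}}=\frac{\omega\wedge\tw}{dV},\qquad w=1+u,$$
$$|\beta|_*^2=\frac{\beta\wedge J\beta\wedge\tw}{dV}=\frac{\varrho}{2}|\beta|^2_{\ti{g}},\qquad \cD\beta=\frac{d\beta\wedge\tw}{dV},\qquad \cL f=\cD d^cf.$$
Diagonalizing $\ti{g}$ with respect to $g$ gives
\begin{equation}\label{alg}
|\beta\wedge\beta'\wedge\tw|\leq|\beta|_*|\beta'|_*,\qquad \frac{\varrho}{2u}|\beta|^2\leq|\beta|_*^2\leq u|\beta|^2.
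\end{equation}
Since $\tw$ is closed, $\int f\,\cD\beta=-\int df\wedge\beta\wedge\tw$, and $\cL$ is self-adjoint.

The only curvature computation we need is that of \cite[Lemmas 3.1 and 3.2]{TWY}, which in this notation gives
$$\cL\log u\geq\frac{\varrho}{2u}\,\frac{dd^c\log\varrho\wedge\omega^{(1,1)}}{dV}-C_0u,$$
with $C_0$ a background constant. As $|d\varrho|^2\leq C\|\varrho\|_{C^2}\,\varrho$, the first term on the right is at least $-C\|\varrho\|_{C^2}/u$. Now $\log w$ is a convex function of $\log u$ with derivative $u/w$, so
\begin{equation}\label{twy}
\cL\log w\geq-C_0u-C\|\varrho\|_{C^2}.
\end{equation}

Let $\Pi$ be the projection of $2$-forms onto their $(2,0)+(0,2)$ part, and set
$$\eta=\|N_J\|_{C^2}+\|\Pi\omega\|_{C^3}.$$
The key point is the following linear statement.

\begin{proposition}\label{prop}
Let $R$ be a closed positive $(1,1)$-current with $\int R\wedge\omega=\int\omega^2$, and let $H$ be the $g$-harmonic form in its class. Then
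$$R=H+dd^c\vp+db,$$
where, for background constants $\alpha,C>0$,
$$|H|\leq C,\qquad \vp\leq0,\qquad \int e^{-\alpha\vp}\leq C,\qquad \|b\|_{L^\infty}\leq C(\eta+\|\Pi H\|_{L^\infty}).$$
If $R$ is smooth, so are $\vp$ and $b$.
\end{proposition}

The form $\omega$ is closed and $g$-self-dual, so for $R=\tw$ we have $H=\omega$. Hence
\begin{equation}\label{pot}
\cL\vp=\varrho-u-\cD b,\qquad |b|\leq C\eta.
\end{equation}
The term $\cD b$ will be handled by integration by parts.

\begin{lemma}\label{weight}
Suppose that $\cL v\geq u-K+\cD\beta$, where $v,\beta$ are smooth and $K>0$ is constant. If $p>0$ and $p\sup|\beta|^2\leq1$, then
\begin{equation}\label{wei}
\int e^{pv}\big(p|dv|_*^2+u\big)\leq2K\int e^{pv}.
\end{equation}
If also $\int e^{p_0v}\leq K$ for some $0<p_0<p$, then $\int e^{pv}u\leq C$, where $C$ depends only on $K,p,p_0,\inf\varrho$ and the background.
\end{lemma}

\begin{proof}
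Multiplying by $e^{pv}$ and integrating gives
$$\int e^{pv}\big(p|dv|_*^2+u-K\big)\leq p\int e^{pv}dv\wedge\beta\wedge\tw\leq\frac12\int e^{pv}\big(p|dv|_*^2+p|\beta|^2u\big),$$
which is \eqref{wei}. By \eqref{alg} we have $|dv|\leq C(|dv|^2_*+u)$, so $f=e^{pv}$ satisfies $\int|df|\leq C\int f$. The Sobolev inequality of $g$ then gives $\|f\|_{L^{4/3}}\leq C\|f\|_{L^1}$. Interpolating $L^1$ between $L^{p_0/p}$ and $L^{4/3}$ bounds $\int f$, and we apply \eqref{wei} again.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(a) assuming Proposition \ref{prop}.}
Let $A=C_0+1$ and $v=\log w-A\vp$. By \eqref{twy} and \eqref{pot},
\begin{equation}\label{vv}
\cL v\geq u-K+\cD(Ab),
\end{equation}
where $K$ depends only on the background and $\|\varrho\|_{C^2}$. Choose a background constant $\ve>0$ with $\ve A\leq\alpha$ and $\ve\sup|Ab|^2\leq1$. Using \eqref{wei}, and separating the set where $u\leq4K$, we get
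$$\int e^{\ve v}u\leq2K\int e^{\ve v}\leq\frac12\int e^{\ve v}u+C\int e^{-\ve A\vp}.$$
Since $\vp\leq0$, it follows that
\begin{equation}\label{small}
\int u^{1+\ve}\leq\int e^{\ve v}w\leq C.
\end{equation}
Next, multiply \eqref{pot} by $-\vp$ and integrate:
$$\int|d\vp|_*^2\leq\int|\vp|\varrho-\int d\vp\wedge b\wedge\tw\leq C+\frac12\int|d\vp|_*^2+\frac12\int|b|^2u.$$
As $\int u=\int\omega^2$, the primitive $a=d^c\vp+b$ satisfies $\int|a|_*^2\leq C$. By minimality the same holds for $a_0$, which proves \eqref{uncond}.\\

\noindent{\bf Proof of Theorem \ref{main}(b) assuming Proposition \ref{prop}.}
We have no Sobolev inequality for $\ti{g}$. We obtain a replacement by combining Proposition \ref{prop} with Sullivan's duality \cite{Su}.

\begin{lemma}\label{dual}
Let $q>1$, and let $f>0$ and $k\geq0$ be smooth with $\cL f\geq-k$. Then
$$\Big(\int f^2\sigma\Big)^{1/2}\leq C_q\Big(\|k\|_{L^q}+\int fu+\int u^{1/2}|df|_*\Big).$$
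\end{lemma}

\begin{proof}
Call the right hand side $\Lambda$. For any $R,H,\vp,b$ as in Proposition \ref{prop},
$$\int R\wedge f\tw=\int fH\wedge\tw+\int\vp\,\cL f+\int b\wedge df\wedge\tw.$$
Here $\vp\,\cL f\leq|\vp|k$, and $\vp$ is bounded in $L^{q/(q-1)}$. So if $C_q$ is large enough, then $\int R\wedge(\Lambda\omega-f\tw)>0$ for every nonzero closed positive $(1,1)$-current $R$.

It follows that $(\Lambda\omega-f\tw+d\beta)^{(1,1)}>0$ for some smooth $1$-form $\beta$. Otherwise the Hahn-Banach theorem would separate this affine space of forms from the open cone of positive forms. The separating functional would be a nonzero closed positive current with $\int R\wedge(\Lambda\omega-f\tw)\leq0$.

Set $\Omega=\Lambda\omega+d\beta$. In dimension $4$ we have $\Omega^2=(\Omega^{(1,1)})^2+|\Pi\Omega|^2dV\geq f^2\sigma$. Integrating gives $\int f^2\sigma\leq\Lambda^2\int\omega^2$.
\end{proof}

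\begin{lemma}\label{moser}
If $r>2$ and $\gamma'>\frac{r}{r-2}$, then $\sup w\leq C\|w\|_{L^r}^{\gamma'}$ with $C$ uniform.
\end{lemma}

\begin{proof}
For $p\geq1$, \eqref{twy} gives $\cL w^p\geq p^2w^p|d\log w|_*^2-Cpw^{p+1}$. In particular
\begin{equation}\label{grad}
p^2\int w^p|d\log w|_*^2\leq Cp\int w^{p+1}.
\end{equation}
Take $q>1$ close to $1$ and define $s$ by $\frac1q=\frac1r+\frac1s$, so that $1<s<2$. Lemma \ref{dual} with $f=w^p$, together with \eqref{grad}, yields
$$\|w^p\|_{L^2}\leq Cp\|w^{p+1}\|_{L^q}\leq Cp\|w\|_{L^r}\|w^p\|_{L^s}.$$
Iterating with $p_j=\frac rs(\frac2s)^j$, $j\geq 0$, we get $\sup w\leq C\|w\|_{L^r}^{1+\sum1/p_j}$. Finally, $\sum1/p_j=\frac{2s}{r(2-s)}$ tends to $\frac{2}{r-2}$ as $q\to1$.
\end{proof}

Now let $a$ satisfy \eqref{prim}, so that $u=\varrho-\cD a$. Multiplying by $w^{r-1}$, integrating, and using \eqref{grad}, we find
$$\int w^r\leq C\int w^{r-1}+C\Big(\int w^r\Big)^{1/2}\Big(\int w^{r-1}|a|_*^2\Big)^{1/2}.$$
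By H\"older's inequality, $\|w\|_{L^r}\leq C(1+\||a|_{\ti{g}}\|^2_{L^{2r}})$. Lemma \ref{moser} with $r=p/2$ now gives \eqref{cond}.\\

\noindent{\bf Beginning of proof of Proposition \ref{prop}.}
Let $\mu=R\wedge\omega$ be the trace measure. It controls all the coefficients of $R$, so $H$ is bounded in every $C^k$. Fix a nonincreasing cutoff function $\zeta$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Given $x\in M$, we use normal coordinates $y$ on a ball $B(x,r_0)$ of fixed small radius, and put $J_0=J(x)$ and $\Theta(x,r)=r^{-2}\mu(B(x,r))$.

We need two facts. The first is the usual Lelong monotonicity,
\begin{equation}\label{mono}
\Theta(x,s)\leq C\,\Theta(x,r)\leq C',\qquad 0<s\leq r\leq r_0.
\end{equation}
It controls the Riesz potential $U(x)=\int d(x,y)^{-2}d\mu(y)$. Indeed, $\Theta(\cdot,2^{-j})$ is bounded, and has $L^1$ norm $O(4^{-j})$ by Fubini's theorem. So its $L^q$ norm is $O(4^{-j/q})$, and summing over $j$ gives
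\begin{equation}\label{riesz}
\|U\|_{L^q}\leq Cq\quad\text{for all }q\geq1.
\end{equation}

The second fact is the cancellation. If $U(x)<\infty$, and $Q$ is a quadratic form of norm at most $1$ with $Q(J_0y)=-Q(y)$, then
\begin{equation}\label{cancel}
\Big|\int\zeta(|y|/r)\frac{Q(y)}{|y|^4}\,d\mu(y)\Big|\leq C\,\Theta(x,r),\qquad 0<r\leq r_0.
\end{equation}
Taking absolute values inside the integral would only give the bound $U(x)$.\\

\noindent{\bf End of proof of Proposition \ref{prop} assuming \eqref{mono} and \eqref{cancel}.}
Let $\nabla$ and $\Delta=-\nabla^*\nabla$ be the Levi-Civita connection and Laplacian of $g$. With $N_J(X,Y)=[JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]$, a direct computation gives, for every function $f$,
$$\Pi\,dd^cf=\cN(df),\qquad dd^cf\wedge\omega^{(1,1)}=(\Delta f+Wf)\,dV.$$
Here $\cN(\beta)=\frac12(J\beta)\circ N_J$, and $W$ is the vector field with $(Wf)\,dV=-d^cf\wedge d\Pi\omega$. Both $\cN$ and $W$ have $C^2$ norm at most $C\eta$. Define $\psi$ and $\Phi$, of mean zero, by
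$$\Delta\psi\,dV=\omega\wedge(R-H),\qquad\Delta\Phi=\psi,$$
and set
$$\vp=\psi-W\Phi-C_1,\qquad b_0=2d^*\cN(d\Phi).$$

The Green function of $-\Delta$ is comparable to $d(x,y)^{-2}$ up to an additive constant. The kernel of $\Delta^{-2}$ is smooth off the diagonal. Near the diagonal it is a constant multiple of $\log d(x,y)$, plus a term whose first two derivatives in $x$ are $O(d(x,y)^{-1})$. Since $\int d(x,y)^{-1}d\mu(y)\leq C$ by \eqref{mono}, we obtain
\begin{equation}\label{kern}
-CU-C\leq\psi\leq-C^{-1}U+C,\qquad|\nabla\Phi|\leq C,\qquad|\nabla^2\Phi|\leq C(1+U).
\end{equation}
Thus $\vp\leq0$ for a suitable background constant $C_1$. Expanding the exponential and using \eqref{riesz}, we get $\int e^{-\alpha\vp}\leq C$ for small $\alpha$.

To bound $b_0$, take an orthonormal frame $e_i$ and write
\begin{equation}\label{bzero}
b_0=-2\sum_i\iota_{e_i}\cN(\nabla_{e_i}d\Phi)-2\sum_i\iota_{e_i}(\nabla_{e_i}\cN)(d\Phi).
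\end{equation}
From $N_J(JX,Y)=-JN_J(X,Y)$ we get $\iota_{JX}\cN(J\beta)=-\iota_X\cN(\beta)$. Replacing $e_i$ by $Je_i$ then shows that the $J$-invariant part of $\nabla^2\Phi$ does not contribute to the first sum. The anti-invariant part at $x$ is determined by the quantities $\nabla^2\Phi(e,e)-\nabla^2\Phi(Je,Je)$ with $|e|=1$. These are given by integrating against a kernel of the form
\begin{equation}\label{anti}
c\,\frac{\langle e,y\rangle^2-\langle J_0e,y\rangle^2}{|y|^4}+O(|y|^{-1}).
\end{equation}
By \eqref{mono} and \eqref{cancel} they are bounded almost everywhere, so $\|b_0\|_{L^\infty}\leq C\eta$.

It remains to treat the exact current $E=R-H-dd^c\vp-db_0$. Its self-dual part $E^+$ is determined by $\Pi E$ and $\omega^{(1,1)}\wedge E$. On self-dual forms, $2(dd^*\cdot)^+$ is the Hodge Laplacian. So the Weitzenb\"ock formula and \eqref{kern} give
$$(db_0)^+=-\cN(d\psi)+O(\eta(1+U)).$$
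We also have
$$\Pi\,dd^c\vp=\cN(d\psi)-\cN(d(W\Phi)),\qquad(\Delta+W)\vp=\Delta\psi+[W,\Delta]\Phi-W^2\Phi,$$
$$\Pi(R-H)=-\Pi H,\qquad\omega^{(1,1)}\wedge(R-H)=\Delta\psi\,dV+\Pi\omega\wedge\Pi H.$$
The terms $\cN(d\psi)$ and $\Delta\psi$ cancel, and we are left with
$$|E^+|\leq C\eta(1+U)+C|\Pi H|.$$
Since $E$ is closed, $d^*E=2d^*E^+$. Hence $E=db_1$ with $b_1=2d^*GE^+$, where $G$ is the Green operator of the Hodge Laplacian. By elliptic estimates and \eqref{riesz},
\begin{equation}\label{bone}
\|b_1\|_{C^{1/5}}\leq C\|b_1\|_{W^{1,5}}\leq C\|E^+\|_{L^5}\leq C(\eta+\|\Pi H\|_{L^\infty}).
\end{equation}
We take $b=b_0+b_1$.\\

\noindent{\bf Proof of \eqref{mono} and \eqref{cancel}.}
By positivity there is a measure $\hat\mu$ on the unit tangent bundle, projecting to $\mu$, such that $\int R\wedge\tau=\int\tau(e,Je)\,d\hat\mu(y,e)$ for all $2$-forms $\tau$. Let $L$ be the plane spanned by $e$ and $J_0e$. Write $y=y^\top+y^\perp$ for the Euclidean splitting along $L$, and $\dv_L\xi$ for the trace over $L$ of the derivative of a vector field $\xi$.

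Let $\omega_0$ be the constant form $\omega^{(1,1)}(x)$. Testing $dR=0$ against $\iota_\xi\omega_0$, and using $J-J_0=O(|y|)$, we get for compactly supported $\xi$
\begin{equation}\label{first}
\Big|\int\dv_L\xi\,d\hat\mu\Big|\leq C\int|y||D\xi|\,d\mu.
\end{equation}
Take $\xi=\zeta(|y|/r)y$ and put $I(r)=\int\zeta(|y|/r)\,d\mu$. Then \eqref{first} gives $2I-rI'\leq Cr(I+rI')$. So $e^{3Cr}r^{-2}I(r)$ is nondecreasing, and \eqref{mono} follows.

Next let $\xi$ be smooth and homogeneous of degree $-1$ on $\mathbb{R}^4\setminus\{0\}$. For $s<r$ put $\zeta_{s,r}=\zeta(|y|/r)-\zeta(|y|/s)\geq0$. Applying \eqref{first} to $\zeta_{s,r}\xi$ gives
\begin{equation}\label{hom}
\Big|\int\zeta_{s,r}\,\dv_L\xi\,d\hat\mu\Big|\leq C\Big(\Theta(x,s)+\Theta(x,r)+\int_{B(x,r)}\frac{d\mu}{|y|}\Big)\leq C\,\Theta(x,r).
\end{equation}
Because $Q(J_0y)=-Q(y)$, the Hessian of $Q$ has zero trace on the complex line $L$. Therefore
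$$\dv_L\frac{\nabla Q}{|y|^2}=-\frac{2\langle\nabla Q,y^\top\rangle}{|y|^4},\qquad
\dv_L\frac{Qy}{|y|^4}=\frac{2Q+\langle\nabla Q,y^\top\rangle}{|y|^4}-\frac{4Q|y^\top|^2}{|y|^6},$$
and so
$$\dv_L\Big(\frac{\nabla Q}{|y|^2}+\frac{2Qy}{|y|^4}\Big)=-\frac{4Q}{|y|^4}+\frac{8Q|y^\perp|^2}{|y|^6},\qquad\dv_L\frac{y}{|y|^2}=\frac{2|y^\perp|^2}{|y|^4}.$$
By \eqref{hom}, the second identity bounds $\int\zeta_{s,r}|y^\perp|^2|y|^{-4}d\hat\mu$ by $C\,\Theta(x,r)$. The first then gives the same bound for $|\int\zeta_{s,r}Q|y|^{-4}d\mu|$. Letting $s\to0$ proves \eqref{cancel}. This completes the proofs of Proposition \ref{prop} and Theorem \ref{main}.

\section{Proof of Theorem \ref{cases}}
By \cite{TWY} it suffices to bound $\sup u$, and by Lemma \ref{moser} it even suffices to bound $\int u^3$. From now on $\vp$ and $b$ are those constructed above for $R=\tw$.\\

\noindent{\bf Proof of (a).}
By interpolation with the background bounds, $\eta$ is as small as we like if $\delta_0$ is small. By \eqref{pot} we can then arrange that $2\sup|Ab|^2\leq1$, where $A=C_0+1$ does not depend on $\sigma$. In view of \eqref{vv} and \eqref{small}, Lemma \ref{weight} applies with $p=2$ and gives $\int u^3\leq\int e^{2v}u\leq C$.\\

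\noindent{\bf Beginning of proof of (b).}
Let $X$ generate the action and let $Z$ be its zero set. After averaging, we may assume that $\omega$ is invariant. The solution of \eqref{scy} is unique (see \cite[\S2]{We}, or the identity in comment 3), so $\tw$ is invariant too. Choose an invariant $a$ in \eqref{prim} and put $h=a(X)$. Then
$$dh=\iota_X\omega-\iota_X\tw.$$
Since $J\iota_X\tw=\iota_{JX}\tw$, for every $1$-form $\beta$ we have
\begin{equation}\label{mom}
\beta\wedge J\iota_X\tw\wedge\tw=\tfrac12\beta(JX)\,\sigma,\qquad d(J\iota_X\tw)\wedge\tw=\tfrac12d\iota_{JX}\sigma.
\end{equation}

\noindent{\bf The case without fixed points.}
By \eqref{mom}, $|\cL h|\leq Cw$ and
$$|dh|_*^2=|\iota_X\omega|_*^2+\frac\varrho2\,\tw(X,JX)-\varrho\,\omega(X,JX)\geq C^{-1}u-C.$$
For the inequality, note that the first term controls $\tw$ on the complex line $\ker\iota_X\omega\cap\ker J\iota_X\omega$, and the second controls it on $\mathbb{C}X$. These two lines are transverse because $\omega(X,JX)>0$.

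Integrating $e^{qh}\cL h$ gives $|q|\int e^{qh}|dh|_*^2\leq C\int e^{qh}(1+|dh|_*^2)$. Hence $\int e^{qh}w\leq C\int e^{qh}$ for $|q|\geq q_0$, with $q_0$ uniform. As $|dh|\leq Cw$, the Sobolev inequality gives $\|e^{qh}\|_{L^{4/3}}\leq C|q|\|e^{qh}\|_{L^1}$, and by iteration
$$\sup e^{\pm q_0h}\leq C\int e^{\pm q_0h}.$$
So the sets $\{h\geq\sup h-C\}$ and $\{h\leq\inf h+C\}$ both have volume at least $C^{-1}$. Since $\int|dh|\leq C$, the Poincar\'e inequality bounds the oscillation of $h$. Subtracting a constant, we may assume $|h|\leq C$.

For a large uniform $q$ we then have $\cL e^{qh}\geq C^{-1}u-C$. By \eqref{twy}, the maximum principle applied to $\log w+Ke^{qh}$, with $K$ large, bounds $u$.\\

When $Z\neq\emptyset$ we need two more lemmas. The first does not use the symmetry.

\begin{lemma}\label{compact}
As $\tw$ ranges over solutions with given bounds on $\sigma$, the forms $b$ lie in a compact subset of $C^0$.
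\end{lemma}

\begin{proof}
We first show that $\sup_x\Theta(x,r)\to0$ as $r\to0$, uniformly in $\tw$. Suppose that $\Theta(x,r)\geq\nu>0$. By \eqref{mono}, $U\geq C^{-1}\nu|\log r|-C$ on $B(x,r)$. So by \eqref{kern}, $\vp\leq-3\delta|\log r|+C$ there, where $\delta=\nu/C$.

We use a smoothing of Chirka's logarithmic function, as in \cite[\S3]{OA}. Let $\rho=(r^2+|y|^2)^{1/2}$. For $J_0$, the forms $dd^c\log\rho$ and $dd^c\rho$ are at least $2r^2\rho^{-4}$ and $\rho^{-1}$ on unit complex lines. Passing to $J$ changes them by $O(\rho^{-1})$ and $O(1)$. Cutting off $\log\rho+C\rho$ at a fixed radius and subtracting a constant therefore gives a function $\chi$ on $M$ with
$$\log r-C\leq\chi\leq0,\qquad\cL\chi\geq\big(C^{-1}r^{-2}\mathbf{1}_{B(x,r)}-C\big)u.$$
Put $v=\delta\chi-\vp-\delta|\log r|$. If $r$ is small in terms of $\nu$, then $v\geq1$ on $B(x,r)$. Moreover $\{v>0\}\subset E_r:=\{\vp<-\delta|\log r|\}$.

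Let $F=1-\zeta$, extended by zero to the negative axis. Multiplying the identity $\cL v=\delta\cL\chi+u-\varrho+\cD b$ by $F(v)$ and integrating gives
$$\delta\int F(v)\cL\chi\leq\int F(v)\varrho+\int F'(v)\big(|dv|_*|b|_*-|dv|_*^2\big)\leq C\int_{E_r}w.$$
Thus $\nu^2\leq C\int_{E_r}w$. The volume of $E_r$ is at most $Cr^{\alpha\delta}$, so by \eqref{uncond} this fails once $r$ is small in terms of $\nu$.

Now $b_1$ and $d\Phi$ are bounded in $C^{1/5}$, by \eqref{bone}, \eqref{kern} and \eqref{riesz}. In the first sum of \eqref{bzero}, split the kernel \eqref{anti} using $\zeta(|y|/r)$. By \eqref{cancel} the inner part is $O(\sup_x\Theta(x,r)+r)$, while for fixed $r$ the outer part is bounded in $C^1$. Hence the forms $b$ are equicontinuous.
\end{proof}

\begin{lemma}\label{cone}
Let $\mathcal{C}$ be the compact set of complex lines $L\subset T_xM$, $x\in M$, with $X(x)\in L$. For every smooth invariant $1$-form $b'$ there is a smooth function $f$ such that $\frac12\omega+db'+dd^cf$ is positive on every $L\in\mathcal{C}$.
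\end{lemma}

\begin{proof}
Suppose not. The Hahn-Banach theorem gives a probability measure on $\mathcal{C}$ whose associated current $S$ satisfies $S(dd^cf)=0$ for all $f$, and $S(\frac12\omega+db')\leq0$. As $S(\omega)>0$, it is enough to show that $S(db')=0$.

Write $S=S_0+S_1$, with $S_0$ the part over $Z$. Then $S_1(\tau)=\int\tau(X,JX)\,d\kappa$ for a measure $\kappa$ on $M\setminus Z$ with $\int|X|^2d\kappa\leq1$. For invariant $\beta$ and $f$ we have
$$d\beta(X,JX)=-JX(\beta(X)),\qquad dd^cf(X,JX)=(JX)^2f.$$
Let $\phi_t$ be the flow of $JX$, which commutes with the action. If $f\geq0$ is invariant and compactly supported in $M\setminus Z$, then $t\mapsto\int f\circ\phi_t\,d\kappa$ is affine and nonnegative on $\mathbb{R}$, hence constant. By monotone convergence and linearity, it is constant for all smooth invariant $f=O(|X|^2)$. This includes $f=\beta(X)$, since $f$ and $df=-\iota_Xd\beta$ vanish on $Z$. Differentiating at $t=0$ gives $S_1(d\beta)=0$ for all invariant $\beta$.

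Consequently $S_0(dd^cf)=0$ for invariant $f$. Taking $f=|X|^2$ shows that $S_0$ only involves lines tangent to $Z$. So $S_0$ is a measure on the two-dimensional components of $Z$, which are closed $J$-holomorphic curves. This measure annihilates the Laplacian of every function on these curves. It is therefore a constant multiple of area on each of them, and $S_0(db')=0$ as well.
\end{proof}

\noindent{\bf The case with fixed points.}
A symplectic circle action with fixed points on a closed $4$-manifold is Hamiltonian \cite{Mc}. Thus $\iota_X\omega=dm_0$, and $\iota_X\tw=dm$ with $m=m_0-h$. The extrema of $m$ are attained on $Z$, where $h=0$, so $|m|\leq C$. By \eqref{mom},
\begin{equation}\label{msq}
\cL m^2\geq C^{-1}\tw(X,JX)-C.
\end{equation}

Let now $A=2(C_0+1)$. The form $b$ is invariant by construction. By Lemma \ref{compact} there is a finite list of smooth invariant $1$-forms, independent of $\tw$, one of which, say $b'$, satisfies $2A^2\sup|b-b'|^2\leq1$. Let $f$ be given by Lemma \ref{cone}, and put $\omega'=\omega+db'+dd^cf$.

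If $\tau$ is a nonzero semipositive $(1,1)$-form at a point and $\tau(X,JX)=0$, then either $X=0$ there or $\ker\tau=\mathbb{C}X$. In both cases $(\omega'-\frac12\omega)\wedge\tau>0$. By compactness there is $K_0$ such that
$$\omega'\wedge\tau+K_0\,\tau(X,JX)\,dV>\tfrac12\,\omega\wedge\tau$$
for all nonzero semipositive $\tau$. There are finitely many choices of $(b',f,K_0)$, and this inequality survives small perturbations of the background, so $f$ and $K_0$ are uniformly bounded.

Taking $\tau=\tw$ and using \eqref{twy}, \eqref{pot} and \eqref{msq}, we see that for a large uniform $K_1$ the function $v=\log w-A(\vp-f-K_1m^2)$ satisfies
$$\cL v\geq u-C+\cD\big(A(b-b')\big).$$
Also $\int e^{p_0v}\leq C$ for small $p_0>0$, by H\"older's inequality and Proposition \ref{prop}. Lemma \ref{weight} with $p=2$ gives $\int u^3\leq C$, and Theorem \ref{cases} is proved.

\section{Proof of Theorem \ref{sharp}}
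We use the Liouville domains with two boundary components of Geiges \cite{Ge} and Mitsumatsu \cite{Mi}. Let $Y$ be the mapping torus of a hyperbolic automorphism of $T^2$ with positive eigenvalues. It has a coframe $d\tau,\alpha,\xi$ with
$$d\alpha=d\tau\wedge\alpha,\qquad d\xi=-d\tau\wedge\xi.$$
Put $c=\frac{p}{p-1}>1$. On $Y\times[-3,3]$, with last coordinate $t$, let $\theta=dt-ct\,d\tau$. Define $J$ by declaring $d\tau+i\alpha$ and $\theta+i\xi$ to be of type $(1,0)$.

For functions $P(t),Q(t)$, the form $T=d(P\alpha+Q\xi)$ equals
$$(P+ctP')\,d\tau\wedge\alpha+Q'\,\theta\wedge\xi+P'\,\theta\wedge\alpha+(ctQ'-Q)\,d\tau\wedge\xi,$$
and
$$T^2=2(PQ)'\,dt\wedge d\tau\wedge\alpha\wedge\xi.$$
Hence $T$ is of type $(1,1)$ exactly when
\begin{equation}\label{ode}
P'=ctQ'-Q,
\end{equation}
and it is then positive exactly when $Q'>0$ and $(PQ)'>0$. The solutions of \eqref{ode} are $Q=\psi'$, $P=ct\psi'-(c+1)\psi$, with $\psi(t)$ arbitrary. We write $T[\psi]$ for the corresponding form.\\

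\noindent{\bf The local solutions.}
For $s>0$ define smooth functions $Q_s,P_s$ of $t$ by
$$t=Q_s(s^2+Q_s^2)^{\frac{c-1}{2}},\qquad P_s=s^2(s^2+Q_s^2)^{\frac{c-1}{2}}.$$
Regarding $Q=Q_s$ as the variable, we have
$$\frac{dP_s}{dQ}=(c-1)s^2Q(s^2+Q^2)^{\frac{c-3}{2}}=ct-Q\frac{dt}{dQ},$$
which is \eqref{ode}. Moreover
$$P_sQ_s=s^2t,\qquad Q_s'>0,\qquad Q_s'(0)=s^{1-c}.$$
Let $\psi_s=(ctQ_s-P_s)/(c+1)$ be the corresponding even potential. As $s\to0$ it converges smoothly away from $t=0$ to $\psi_0=\frac{c}{c+1}|t|^{1+1/c}$.\\

\noindent{\bf Closing up.}
Let $\psi_*$ be a smooth even function which vanishes on $[-1,1]$ and has $\psi_*'''>0$ for $t>1$. The associated $P_*,Q_*$ and their first derivatives are positive for $t>1$. For the potential $\psi_s+\psi_*$ we therefore have $Q'>0$ and
$$(PQ)'\geq s^2+(P_*Q_*)'.$$
So $T[\psi_s+\psi_*]$ is positive everywhere if $s>0$, and is positive on $\{|t|>1\}$ if $s=0$.

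Let $\chi(t)$ be an even cutoff function which equals $1$ on $[-2,2]$ and $0$ near $\pm3$, and set
$$\tw_s=T[\psi_*+\chi\psi_s+(1-\chi)\psi_0].$$
If $s_0$ is small, then for $0<s\leq s_0$ these are smooth compatible symplectic forms. Near the boundary their primitives $\lambda=P\alpha+Q\xi$ are independent of $s$. On each slice we have $\lambda\wedge d\lambda=2PQ\,d\tau\wedge\alpha\wedge\xi$, and $PQ$ has the sign of $t$. So both boundary components are convex of contact type.

Every closed contact $3$-manifold has a concave symplectic filling \cite{EH}. Capping off both components, we embed $(Y\times[-3,3],\tw_{s_0})$ in a closed symplectic manifold $(M,\omega)$. Extend $J$ to an $\omega$-compatible structure on $M$, and extend $\tw_s$ by $\omega$. Then $\tw_s$ is compatible with $J$ and cohomologous to $\omega$.

On $\{|t|\leq1\}$ we have $\tw_s^2=2s^2\,dt\wedge d\tau\wedge\alpha\wedge\xi$, and away from $\{t=0\}$ the forms $\tw_s$ converge smoothly. Hence $\tw_s^2$ converges in $C^\infty(M)$, and $\inf\varrho_s$ is comparable to $s^2$. On the other hand, $\tr{g}{\ti{g}_s}\geq C^{-1}Q_s'$ on $\{|t|\leq1\}$. At $t=0$ this gives
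$$\sup_M\tr{g}{\ti{g}_s}\geq C^{-1}s^{-\frac{1}{p-1}}.$$
Finally, $(Q_s')^p\to c^{-p}|t|^{-1}$ for $t\neq0$, so $\|\tr{g}{\ti{g}_s}\|_{L^p}\to\infty$ by Fatou's lemma. This proves Theorem \ref{sharp}.

\end{document}
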